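# The Calkin algebra is universal if and only if the Continuum Hypothesis holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farah, Hirshberg and Vignati proved that the Continuum Hypothesis (CH) implies that every C\*-algebra of density character at most $2^{\aleph_0}$ embeds into the Calkin algebra. They asked whether this conclusion is consistent with the failure of CH. We prove in ZFC that it is not: it is equivalent to CH, even when restricted to nuclear C\*-algebras. The corresponding question for $\mathcal P(\mathbb N)/\mathrm{Fin}$ is known to have the opposite answer.

## 1. Introduction

Let $H$ be the separable infinite-dimensional Hilbert space, and let $\pi\colon\mathcal B(H)\to\mathcal Q(H)$ be the quotient map onto the Calkin algebra. Write $\mathfrak c=2^{\aleph_0}$. *Density* means density character, and an *embedding* is an injective $*$-homomorphism, not necessarily unital. The Calkin algebra has cardinality and density $\mathfrak c$. It is *$\mathfrak c$-universal* if every C\*-algebra of density at most $\mathfrak c$ embeds into it.

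### Previous results

Farah, Hirshberg and Vignati [FHV, Theorem A] proved that every C\*-algebra of density at most $\aleph_1$ embeds into $\mathcal Q(H)$. Hence CH implies that $\mathcal Q(H)$ is $\mathfrak c$-universal. Farah, Katsimpas and Vaccaro [FKV] proved that any given C\*-algebra embeds into $\mathcal Q(H)$ in a ccc forcing extension. They also proved that Martin's Axiom (MA) implies that every C\*-algebra of density *less than* $\mathfrak c$ embeds.

Failure of $\mathfrak c$-universality was known under various additional hypotheses:

- under the Proper Forcing Axiom, by Vignati [Vi] and McKenney–Vignati [MV];
- under the Open Colouring Axiom, by Vaccaro [Va];
- in the Cohen model, by Vaccaro and by Głodkowski–Koszmider (see [GK]);
- when $\mathfrak c$ is regular and $\aleph_2<\mathfrak c<2^{\aleph_1}$, and under related arithmetic assumptions, by the club-guessing method of Kojman–Shelah [KS] and Shelah–Usvyatsov [SU] (see [FHV, §3]).

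In the commutative setting, universality does not require CH. Laver [La] proved that it is consistent with $\neg$CH that every linear order of size $\mathfrak c$ embeds into $\mathcal P(\mathbb N)/\mathrm{Fin}$. Baumgartner, Frankiewicz and Zbierski [BFZ] proved the same for Boolean algebras. Whether $\mathcal Q(H)$ can be $\mathfrak c$-universal when CH fails was asked in [FHV, §6.1]. To my knowledge the question has remained open, even under MA.

### New results

A C\*-algebra is *AF* if it is the closure of a directed union of finite-dimensional $*$-subalgebras. If $A$ is AF and $\mathcal O_2$ is the Cuntz algebra, then $A\otimes\mathcal O_2$ is nuclear.

**Theorem A.** *The following are equivalent in ZFC.*

1. *The Continuum Hypothesis.*
2. *Every C\*-algebra of density at most $\mathfrak c$ embeds into $\mathcal Q(H)$.*
3. *Every nuclear C\*-algebra of density at most $\mathfrak c$ embeds into $\mathcal Q(H)$.*
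4. *For every unital AF algebra $A$ of density at most $\mathfrak c$, the algebra $A\otimes\mathcal O_2$ embeds into $\mathcal Q(H)$.*

The implication (1)⇒(2) is from [FHV], and (2)⇒(3)⇒(4) are trivial. The new implication is (4)⇒(1). One cannot replace "nuclear" by "abelian" in (3): in the model of [BFZ], every abelian C\*-algebra of density at most $\mathfrak c$ embeds into $\ell_\infty/c_0\subseteq\mathcal Q(H)$.

The main step is an explicit example, which is of interest when $2^{\aleph_1}=\mathfrak c$.

**Theorem B.** *In ZFC there is a unital AF algebra $A$ of density at most $2^{\aleph_1}$ such that $A\otimes\mathcal O_2$ does not embed into $\mathcal Q(H)$.*

Theorem A also shows that the bounds of [FHV] and [FKV] are jointly sharp in every model of MA.

**Corollary C.** *Assume MA, and let $\kappa$ be an infinite cardinal. Every C\*-algebra of density at most $\kappa$ embeds into $\mathcal Q(H)$ if and only if $\kappa<\max(\aleph_2,\mathfrak c)$.*

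Section 2 proves a rigidity lemma for singular values, and Section 3 deduces Theorem B. Sections 4 and 5 show that (4) and $\neg$CH together imply $2^{\aleph_1}=\mathfrak c$. Theorem B then gives a contradiction.

The proof of (4)⇒(1) uses no forcing. Apart from textbook facts, it uses only Shelah's club-guessing theorem, stated in Section 5.

## 2. A rigidity lemma

### Singular values

For a bounded operator $T$ between infinite-dimensional Hilbert spaces and $n\ge0$, put
$$s_n(T)=\inf\{\|T-F\|:\operatorname{rank}F\le n\}.$$
These numbers decrease to the distance from $T$ to the compact operators. We use the standard facts
$$s_{m+n}(S+T)\le s_m(S)+s_n(T),\qquad s_{m+n}(ST)\le s_m(S)s_n(T),$$
$$s_n(XTY)\le\|X\|\,s_n(T)\,\|Y\|,\qquad s_n(T^*)=s_n(T),$$
and the min–max formula
$$s_n(T)=\sup_{\dim E=n+1}\ \min_{\zeta\in E,\ \|\zeta\|=1}\|T\zeta\|.$$
This formula has two consequences.

**(S1)** $s_n(T)\le s_{2n}(T\oplus T)$. To see this, consider the subspaces $E\oplus E$.

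**(S2)** For fixed $X\in\mathcal B(H)$, $n$ and $t$, the set $\{T:s_n(XT)>t\}$ is open in the strong operator topology. Indeed, strong convergence is uniform on the unit sphere of a finite-dimensional subspace.

### Rigid pairs

Let $P$ be the free unital complex $*$-algebra on finitely many self-adjoint variables $x_1,\dots,x_d$. For $R\subseteq P$, let $\langle R\rangle$ be the two-sided $*$-ideal generated by $R$. For an ideal $J$, let $J^2$ be the linear span of the products of two elements of $J$. No closures are taken.

Call a pair $(R,W)$ of nonempty finite subsets of $P$ *rigid* if
$$W\subseteq\langle R\rangle+\langle W\rangle^2 .$$

**Lemma 2.1.** *For every rigid pair $(R,W)$ there are $\varepsilon>0$ and an integer $C\ge1$ with the following property. Let $T=(T_1,\dots,T_d)$ be self-adjoint contractions on $H$, let $V_1,V_2\in\mathcal B(H)$ be isometries with orthogonal ranges, and let $n\geq1$. Suppose that*

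- *$s_n(f(T))\le\varepsilon$ for all $f\in R$;*
- *$s_n([T_j,V_i])\le\varepsilon$ for all $i,j$;*
- *$w(T)$ is compact for all $w\in W$.*

*Then $s_{Cn}(w(T))\le 1/4$ for all $w\in W$.*

The point is that the compactness hypothesis carries no rate, while the conclusion is uniform.

*Proof.* Suppose the hypotheses hold for some $\varepsilon$, to be specified below. Put $\mu(m)=\max_{w\in W}s_m(w(T))$. We first show that there is an integer $K\ge1$, depending only on $(R,W)$, such that
$$\mu(Km)\le K\mu(m)^2+K\varepsilon\qquad(m\ge n),\tag{2.1}$$
$$s_{m+Kn}\big(w(T)\oplus w(T)\big)\le s_m(w(T))+K\varepsilon\qquad(m\ge0,\ w\in W).\tag{2.2}$$
Both assertions remain true when $K$ is increased, so we may treat them separately.

For (2.1), fix an expression of each $w\in W$ as a finite sum of terms $g_1fg_2$ and $g_1w'g_2w''g_3$. Here $f\in R\cup R^*$, $w',w''\in W\cup W^*$ and $g_i\in P$. The norms $\|g_i(T)\|$ are bounded independently of $T$. Evaluated at $T$, a term of the first kind has $s_m$ at most a constant times $\varepsilon$. A term of the second kind has $s_{2m}$ at most a constant times $\mu(m)^2$. Summing gives (2.1).

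For (2.2), let $V=(V_1\ V_2)\colon H\oplus H\to H$. This is an isometry. With $S=w(T)$ we have
$$S\oplus S=V^*SV+V^*\big([V_1,S]\ \ [V_2,S]\big).$$
By the Leibniz rule, $[V_i,S]$ is a sum of a fixed number of terms $g_1(T)[V_i,T_j]g_2(T)$, with fixed polynomials $g_1,g_2$. This gives (2.2).

Choose an integer $L$ with $2^L\ge K(K+1)$, and set
$$\tau=\frac1{4K},\qquad \varepsilon=\frac{\tau}{2K(L+1)},\qquad C=K+1.$$
Put $m_j=(K+2^j)n$ and $\mu_j=\mu(m_j)$ for $j\ge 0$. Since $2m_j=m_{j+1}+Kn$, (S1) and (2.2) give
$$\mu_j\le\mu_{j+1}+K\varepsilon.\tag{2.3}$$
Since $m_{j+L}\ge Km_j$, applying (2.3) $L$ times and then (2.1) gives
$$\mu_j\le\mu(Km_j)+LK\varepsilon\le K\mu_j^2+\tau/2.\tag{2.4}$$

Suppose that $\mu_{j+1}\le\tau$. Then $\mu_j\le2\tau=1/(2K)$ by (2.3). So (2.4) gives $\mu_j\le\mu_j/2+\tau/2$, that is, $\mu_j\le\tau$.

The operators $w(T)$ are compact, so $\mu_j\le\tau$ for all large $j$. By downward induction, $\mu(Cn)=\mu_0\le\tau\le1/4$. ∎

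### Lifts

Let $A$ be unital, and suppose that $\Psi\colon A\otimes\mathcal O_2\to\mathcal Q(H)$ is an embedding. Every nonzero corner of $\mathcal Q(H)$ is isomorphic to $\mathcal Q(H)$, so we may assume that $\Psi$ is unital.

For every self-adjoint contraction $y\in A$, fix a self-adjoint contraction $\hat y\in\mathcal B(H)$ with $\pi(\hat y)=\Psi(y\otimes1)$. The lift $\hat y$ depends only on the element $y$.

We also fix isometries $V_1,V_2\in\mathcal B(H)$ with orthogonal ranges such that every $[\hat y,V_i]$ is compact. To obtain them, let $t_1,t_2$ be the standard generators of $\mathcal O_2$. Then $t_1$ and $t_2t_1$ are isometries with orthogonal ranges, and their range projections do not sum to $1$. Lift the row $\big(\Psi(1\otimes t_1)\ \ \Psi(1\otimes t_2t_1)\big)$ to an operator $X\colon H\oplus H\to H$. Since $X^*X-1$ is compact, the partial isometry in the polar decomposition of $X$ is a compact perturbation of $X$. Its kernel is finite-dimensional and its range has infinite codimension. A finite-rank perturbation of it is therefore an isometry $(V_1\ V_2)$, as required.

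### A source of AF algebras

Let $\Lambda$ be a set and $\kappa$ a cardinal, and put $Z=\Lambda\times[\kappa]^{<\omega}$. For $\eta<\kappa$, the *flip* $u_\eta$ is the self-adjoint unitary on $\ell_2(Z)$ induced by the permutation
$$(b,F)\mapsto(b,F\mathbin\triangle\{\eta\}).$$
The flips commute. A *diagonal projection* is multiplication by the indicator function of a subset of $Z$.

**Lemma 2.2.** *The C\*-algebra generated by the flips and any family of diagonal projections is unital and AF.*

*Proof.* Finitely many flips generate a finite group $\Gamma$. The $\Gamma$-conjugates of finitely many diagonal projections generate a finite-dimensional unital abelian algebra $D$. The span of $D\Gamma$ is then a finite-dimensional $*$-algebra. Thus every finite set of generators generates a finite-dimensional algebra. ∎

## 3. Proof of Theorem B

The algebra encodes all branches of a tree of height $\omega_1$. Given an embedding, Lemma 2.1 will show that two branches making opposite choices at a node cannot both have a certain property. We then construct a branch that avoids this property at every node, and show that this is impossible.

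### 3.1. The relations

Consider self-adjoint variables $p,p',a_0,a_1,l,r,q,q',u$, and write $k=1-l-r$. We use two finite groups of polynomial relations.

**(I)** Relations in $p,p',a_0,a_1$:

- $p,p',a_0,a_1$ are projections, $pp'=0$ and $a_0a_1=0$;
- each of $p,p'$ commutes with each of $a_0,a_1$.

**(II)** Relations in $p,p',l,r,q,q',u$:

- $l,r$ are projections, $lr=0$ and $u^2=1$;
- each of $p,p'$ commutes with each of $l,r$;
- $pl=q$ and $(p+p')r=q'$;
- $(upru)\,pk=pk$ and $(upru)\,p'k=p'k$.

Now take two copies $(p_0,p_0')$ and $(p_1,p_1')$ of $(p,p')$, and a single copy of each other variable. Let $R$ consist of the polynomials expressing (I) and (II) for $(p,p')=(p_0,p_0')$ and for $(p,p')=(p_1,p_1')$. Let $W=\{w_0,w_1\}$, where
$$w_i=(1-a_i)p_ir.$$

**Lemma 3.1.** *The pair $(R,W)$ is rigid.*

*Proof.* Work in the quotient by $\langle R\rangle$, and let $J$ be the $*$-ideal generated by $w_0,w_1$. We must show that $w_i\in J^2$.

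The elements $l,r,k$ are orthogonal projections with sum $1$, and they commute with $p_0,p_0',p_1,p_1'$. Put $e_i=p_ir$. This is a projection, and $e_i=a_ie_i+w_i$. Since $a_0a_1=0$,
$$e_0e_1=(a_0e_0+w_0)^*(a_1e_1+w_1)\in J.$$
Fix $i$ and let $j=1-i$. By the last relations in (II) and $u^2=1$,
$$p_ip_j'k=(p_ik)^*(p_j'k)=(p_ik)^*\,u\,e_ie_j\,u\,(p_j'k)\in J.$$
Let $z=p_ip_j'p_i$. Using $p_il=q=p_jl$, $\;p_j'r=q'-e_j$ and $q'e_i=e_i$, we obtain
$$\begin{aligned}
zl&=p_ip_j'p_jl=0,\\
zr&=e_i(q'-e_j)e_i=e_i-(e_ie_j)(e_ie_j)^*,\\
zk&=(p_ip_j'k)(p_ip_j'k)^*.
\end{aligned}$$
Adding these gives $z\equiv e_i \pmod{J^2}$. By (I), $z$ commutes with $a_i$. Hence $e_i$ commutes with $a_i$ modulo $J^2$, and
$$w_i=(1-a_i)e_ie_i\equiv e_i(1-a_i)e_i=w_i^*w_i\equiv0\pmod{J^2}.\qquad∎$$

For the rest of this section, let $\varepsilon$ and $C$ be given by Lemma 2.1 for this pair.

### 3.2. The algebra

Let $\Omega=\prod_{\eta<\omega_1}\{0,1\}^\eta$. Thus $g\in\Omega$ assigns to each $\eta<\omega_1$ a function $g(\eta)\colon\eta\to\{0,1\}$. For $\xi<\eta$, write $g(\xi,\eta)=g(\eta)(\xi)$. For $b,g\in\Omega$, let $\Delta(b,g)$ be the least $\eta$ with $b(\eta)\ne g(\eta)$, and put $\Delta(g,g)=\omega_1$.

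Let $Z=\Omega\times[\omega_1]^{<\omega}$. For $g\in\Omega$, $\xi,\eta<\omega_1$ and $i\in\{0,1\}$, define diagonal projections on $\ell_2(Z)$ as follows. Each is the indicator of the set of $(b,F)\in Z$ with $F\ne\emptyset$ that satisfy the stated condition.
$$\begin{array}{ll}
l_\eta: & \min F<\eta,\\
r_\eta: & \min F=\eta,\\
p_g: & \min F<\Delta(b,g),\\
p_g': & \min F=\Delta(b,g),\\
a_{i,\xi}: & \min F>\xi\ \text{ and }\ b(\xi,\min F)=i.
\end{array}$$
Let $A$ be the C\*-algebra generated by these projections and the flips $u_\eta$, $\eta<\omega_1$. By Lemma 2.2 it is unital and AF. Its density is at most $|\Omega|=2^{\aleph_1}$. Put
$$q_{g,\eta}=p_gl_\eta,\qquad q'_{g,\eta}=(p_g+p_g')r_\eta .$$

**Lemma 3.2.** *Let $g\in\Omega$ and $\xi,\eta<\omega_1$.*

*(a) For fixed $\eta$, the elements $q_{g,\eta}$ and $q'_{g,\eta}$ depend only on $g{\restriction}\eta$.*

*(b) The tuple $(p_g,p_g',a_{0,\eta},a_{1,\eta},l_\eta,r_\eta,q_{g,\eta},q'_{g,\eta},u_\eta)$ satisfies (I) and (II).*

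*(c) If $\xi<\eta$ and $g(\xi,\eta)=i$, then $(1-a_{i,\xi})p_gr_\eta=0$.*

*(d) $\|(1-a_{i,\xi})p_gr_\xi\|=1$ for both $i=0$ and $i=1$.*

*Proof.* (a) If $\min F<\eta$, then whether $\min F<\Delta(b,g)$ depends on $g$ only through $g{\restriction}\eta$. The projection $q'_{g,\eta}$ is given by the condition that $\min F=\eta$ and $b{\restriction}\eta=g{\restriction}\eta$.

(b) Only the last line of (II) needs comment. Let $(b,F)$ lie in the support of $(p_g+p_g')(1-l_\eta-r_\eta)$. Then $\eta<\min F\le\Delta(b,g)$. Hence $\min(F\mathbin\triangle\{\eta\})=\eta<\Delta(b,g)$. So $(b,F)$ lies in the support of the diagonal projection $u_\eta p_gr_\eta u_\eta$.

(c) If $\min F=\eta<\Delta(b,g)$, then $b(\xi,\min F)=g(\xi,\eta)=i$.

(d) We have $a_{i,\xi}r_\xi=0$, and $(g,\{\xi\})$ lies in the support of $p_gr_\xi$. ∎

### 3.3. There is no embedding

Suppose that $A\otimes\mathcal O_2$ embeds into $\mathcal Q(H)$. Fix lifts $\hat y$ and isometries $V_1,V_2$ as in Section 2.

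For $g\in\Omega$ and $\eta<\omega_1$, lift the tuple in Lemma 3.2(b). The polynomials expressing (I) and (II) take compact values on the lifted tuple. The commutators of its entries with $V_1$ and $V_2$ are also compact. Choose $N(g,\eta)\ge1$ such that each of these finitely many compact operators $S$ satisfies $s_{N(g,\eta)}(S)\le\varepsilon$.

Let $\xi<\eta<\omega_1$ and $t\in\prod_{\zeta<\eta}\{0,1\}^\zeta$. Call $i\in\{0,1\}$ *exceptional for $(t,\xi)$* if there are $g\in\Omega$ and $n\ge\max\{N(g,\xi),N(g,\eta)\}$ such that
$$g{\restriction}\eta=t,\qquad g(\xi,\eta)=i,\qquad s_{Cn}\big((1-\hat a_{i,\xi})\,\hat p_g\,\hat r_\eta\big)>\tfrac14 .\tag{3.1}$$

**Claim.** *At most one $i$ is exceptional for $(t,\xi)$.*

*Proof.* Suppose that $(g_0,n_0)$ and $(g_1,n_1)$ witness that $0$ and $1$ are exceptional. Let $n=\max(n_0,n_1)$. Evaluate the variables of $(R,W)$ by
$$(p_i,p_i')\mapsto(\hat p_{g_i},\hat p'_{g_i}),\qquad a_i\mapsto\hat a_{i,\xi},\qquad (l,r,q,q',u)\mapsto(\hat l_\eta,\hat r_\eta,\hat q_{g_0,\eta},\hat q'_{g_0,\eta},\hat u_\eta).$$
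By Lemma 3.2(a), the operators assigned to $q$ and $q'$ do not change if $g_0$ is replaced by $g_1$.

For each $i$, the relations (I) for $(p_i,p_i')$ have $s_n\le\varepsilon$ because $n\ge N(g_i,\xi)$. The relations (II) for $(p_i,p_i')$ have $s_n\le\varepsilon$ because $n\ge N(g_i,\eta)$. The same inequalities give the required bounds on all commutators with $V_1,V_2$. By Lemma 3.2(c), the values of $w_0$ and $w_1$ are compact.

Lemma 2.1 therefore gives
$$s_{Cn}\big((1-\hat a_{i,\xi})\hat p_{g_i}\hat r_\eta\big)\le\tfrac14\qquad(i=0,1).$$
For an $i$ with $n_i=n$, this contradicts (3.1). ∎

Using the Claim, define $g\in\Omega$ by recursion on $\eta$ so that
$$g(\xi,\eta)\text{ is not exceptional for }(g{\restriction}\eta,\xi)\qquad\text{whenever }\xi<\eta<\omega_1.\tag{3.2}$$
There are $n$ and an uncountable $X\subseteq\omega_1$ with $N(g,\eta)=n$ for all $\eta\in X$.

The unit ball of $\mathcal B(H)$ is second countable in the strong operator topology. Hence there is $\xi\in X$ such that every strong neighbourhood of $\hat r_\xi$ contains $\hat r_\eta$ for uncountably many $\eta\in X$.

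By Lemma 3.2(d), for both values of $i$ the operator $(1-\hat a_{i,\xi})\hat p_g\hat r_\xi$ has essential norm $1$. So by (S2), the set
$$\big\{T:\ s_{Cn}\big((1-\hat a_{i,\xi})\hat p_gT\big)>\tfrac14\ \text{ for }i=0,1\big\}$$
is a strong neighbourhood of $\hat r_\xi$. It therefore contains $\hat r_\eta$ for some $\eta\in X$ with $\eta>\xi$.

Now $(g,n)$ witnesses that $g(\xi,\eta)$ is exceptional for $(g{\restriction}\eta,\xi)$. This contradicts (3.2) and proves Theorem B. ∎

## 4. A combinatorial consequence of one embedding

Theorem B settles the problem when $2^{\aleph_1}=\mathfrak c$. Among the remaining cases, $\mathfrak c=\aleph_2<2^{\aleph_1}$ needs a second application of Lemma 2.1, because the club-guessing theorem used below does not apply to $\aleph_2$.

For an infinite cardinal $\theta$ and each $\beta<\theta^+$, fix an injection $\rho_\theta(\cdot,\beta)\colon\beta\to\theta$. These functions have the following property.

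**(U)** If $I\subseteq\theta^+$ has cardinality $\theta^+$ and $\nu<\theta$, then $\rho_\theta(\alpha,\beta)\ge\nu$ for some $\alpha<\beta$ in $I$.

To see this, take $\beta\in I$ with $|I\cap\beta|=\theta$ and use injectivity. We write $\rho=\rho_{\omega_1}$.

Let **(D)** be the following statement.

> There are countable families $\mathcal U_\alpha\subseteq\mathcal P(\omega_1)$, for $\alpha<\omega_2$, such that whenever $\alpha<\beta<\omega_2$ and $\xi\le\rho(\alpha,\beta)$, there are $U\in\mathcal U_\alpha$ and $U'\in\mathcal U_\beta$ with $U\cap U'=\{\xi\}$.

**Proposition 4.1.** *There is a unital AF algebra $B$ of density at most $\aleph_2$ such that, if $B\otimes\mathcal O_2$ embeds into $\mathcal Q(H)$, then (D) holds.*

The algebra encodes combinatorial data by commuting and anticommuting self-adjoint unitaries, a device used in [Fa].

*Proof.* For $\alpha<\beta<\omega_2$, enumerate the countable set $\{\xi:\xi\le\rho(\alpha,\beta)\}$ as $\{\zeta_j(\alpha,\beta):j<\omega\}$, with repetitions allowed.

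Let $Z=\omega_1\times[\omega_2]^{<\omega}$, with flips $u_\alpha$ for $\alpha<\omega_2$. For $\xi<\omega_1$, let $e_\xi$ be the diagonal projection supported on $\{\xi\}\times[\omega_2]^{<\omega}$. For $\beta<\omega_2$ and $j<\omega$, let $d_{\beta,j}$ be multiplication by the function
$$(\xi,F)\mapsto(-1)^{|\{\alpha\in F\cap\beta\ :\ \zeta_j(\alpha,\beta)=\xi\}|}.$$
Let $B$ be generated by all $u_\alpha$, $e_\xi$ and $d_{\beta,j}$. It has density at most $\aleph_2$. It is unital and AF by Lemma 2.2, since $(1+d_{\beta,j})/2$ is a diagonal projection.

For $\alpha<\beta$, replacing $F$ by $F\mathbin\triangle\{\alpha\}$ changes the displayed sign exactly when $\xi=\zeta_j(\alpha,\beta)$. Hence
$$e_{\zeta_j(\alpha,\beta)}=\tfrac12\big(1-u_\alpha d_{\beta,j}u_\alpha d_{\beta,j}\big).\tag{4.1}$$

In two self-adjoint variables $x,y$, the pair
$$R=\{x^2-x,\ y^2-y,\ xy-yx\},\qquad W=\{xy\}$$
is rigid, because $xy\equiv(xy)^2$ modulo $\langle R\rangle$. Let $\varepsilon$ and $C$ be given by Lemma 2.1 for this pair.

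Assume that $B\otimes\mathcal O_2$ embeds, and fix lifts and isometries $V_1,V_2$ as in Section 2. Fix a countable base for the strong topology on the unit ball of $\mathcal B(H)$.

For a self-adjoint contraction $b\in B$, an integer $n\ge1$ and a basic open set $O$, let $U(b,n,O)$ be the set of $\eta<\omega_1$ such that $\hat e_\eta\in O$ and each of
$$\hat e_\eta^2-\hat e_\eta,\qquad[\hat e_\eta,\hat b],\qquad[\hat e_\eta,V_1],\qquad[\hat e_\eta,V_2]$$
has $s_n\le\varepsilon/4$. Let $\mathcal U_\alpha$ consist of all sets $U(b,n,O)$ with $b\in\{u_\alpha\}\cup\{d_{\alpha,j}:j<\omega\}$. This family is countable.

Fix $\alpha<\beta$ and $\xi=\zeta_j(\alpha,\beta)$. Write $u=\hat u_\alpha$ and $d=\hat d_{\beta,j}$. By (4.1), the operator
$$S=\hat e_\xi-\tfrac12(1-udud)$$
is compact. Since $e_\xi$ is a central projection in $B$, we can choose $n\geq 1$ such that each of
$$S,\quad \hat e_\xi^2-\hat e_\xi,\quad[\hat e_\xi,u],\quad[\hat e_\xi,d],\quad[\hat e_\xi,V_1],\quad[\hat e_\xi,V_2]$$
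has $s_n\le\varepsilon/4$. The operator $\hat e_\xi^2$ has essential norm $1$. By (S2), there is a basic open set $O\ni\hat e_\xi$ such that
$$s_{6Cn}(\hat e_\xi T)>\tfrac14\qquad(T\in O).\tag{4.2}$$

Put $U=U(u_\alpha,n,O)\in\mathcal U_\alpha$ and $U'=U(d_{\beta,j},n,O)\in\mathcal U_\beta$. Both contain $\xi$. Suppose that $\eta\in U\cap U'$ and $\eta\neq\xi$. We have
$$[\hat e_\eta,\hat e_\xi]=\hat e_\eta S-S\hat e_\eta-\tfrac12[\hat e_\eta,udud].$$
Expanding the last commutator into four terms gives
$$s_{6n}([\hat e_\eta,\hat e_\xi])\le2\cdot\tfrac\varepsilon4+\tfrac12\cdot4\cdot\tfrac\varepsilon4=\varepsilon.$$
Also $\hat e_\xi\hat e_\eta$ is compact, since $e_\xi e_\eta=0$. So Lemma 2.1 applies to $(\hat e_\xi,\hat e_\eta)$ with $6n$ in place of $n$, and gives $s_{6Cn}(\hat e_\xi\hat e_\eta)\le1/4$. This contradicts (4.2). Hence $U\cap U'=\{\xi\}$. ∎

## 5. Universality and cardinal arithmetic

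We use the following consequence of Shelah's club-guessing theorem [Sh, Chapter III, §2]; see also [SS, Theorem 1.1].

**Club guessing.** *If $\lambda\ge\aleph_3$ is regular, there is a family $\mathcal C$ of at most $\lambda$ subsets of $\lambda$, each of order type $\omega_1$, such that every closed unbounded subset of $\lambda$ includes a member of $\mathcal C$.*

**Proposition 5.1.** *Let $M$ be a C\*-algebra of cardinality $\mathfrak c$ into which every unital abelian AF algebra of density at most $\mathfrak c$ embeds.*

*(a) The cardinal $\mathfrak c$ is regular.*

*(b) If $\mathfrak c\ge\aleph_3$, then $2^{\aleph_1}=\mathfrak c$.*

*(c) If $\mathfrak c=\aleph_2$ and (D) holds, then $2^{\aleph_1}=\mathfrak c$.*

Part (b) is a variant of the argument of Kojman and Shelah [KS]. We include a proof for completeness.

*Proof.* A unital C\*-subalgebra of $\ell_\infty(X)$ generated by at most $\mathfrak c$ indicator functions is AF, so it embeds into $M$. Enumerate $M$ in order type $\mathfrak c$, and let $M_\gamma$ be the set of its first $\gamma$ elements.

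**(a)** Suppose that $\theta=\operatorname{cf}(\mathfrak c)<\mathfrak c$. Let $(\gamma_\nu)_{\nu<\theta}$ be increasing and cofinal in $\mathfrak c$. For each $\nu$, since $|M_{\gamma_\nu}|<\mathfrak c$, we can choose
$$t_\nu\in(0,1)\setminus\{\|xy\|:x,y\in M_{\gamma_\nu}\}.$$
Define functions $h_\alpha\in\ell_\infty([\theta^+]^2)$, for $\alpha<\theta^+$, as follows. At a pair $\{\alpha,\beta\}$ with $\alpha<\beta$, both $h_\alpha$ and $h_\beta$ take the value $\sqrt{t_{\rho_\theta(\alpha,\beta)}}$, and all the other functions vanish. Then
$$\|h_\alpha h_\beta\|=t_{\rho_\theta(\alpha,\beta)}\qquad(\alpha<\beta).$$

The functions $h_\alpha$ lie in the unital C\*-algebra generated by the indicators of the sets $\{h_\alpha>s\}$, for $\alpha<\theta^+$ and $s\in\mathbb Q$. As $\theta^+\le\mathfrak c$, this algebra has an embedding $f$ into $M$.

For some $\nu$, the set $I=\{\alpha:f(h_\alpha)\in M_{\gamma_\nu}\}$ has cardinality $\theta^+$. By (U), there are $\alpha<\beta$ in $I$ with $\nu'=\rho_\theta(\alpha,\beta)\ge\nu$. Then $f(h_\alpha)$ and $f(h_\beta)$ lie in $M_{\gamma_{\nu'}}$, and their product has norm $t_{\nu'}$. This is a contradiction.

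**(b)** By (a), club guessing applies to $\lambda=\mathfrak c$. Fix $\mathcal C$. For $S\subseteq\omega_1$ and $Y\in\mathcal C$ with increasing enumeration $(\gamma_i)_{i<\omega_1}$, put $Y_S=\{\gamma_{i+1}:i\in S\}$.

Fix $S\subseteq\omega_1$. Let $f$ embed into $M$ the unital C\*-subalgebra of $\ell_\infty(\lambda)$ generated by the functions $1_{[0,\beta)}$, for $\beta<\lambda$, and $1_{Y_S}$, for $Y\in\mathcal C$. Write $z_\beta=f(1_{[0,\beta)})$. For $m\in M$, let $h(m)$ be the least $\beta$ with $mz_\beta=m$, or $0$ if there is none.

The nonzero limit ordinals $\gamma<\lambda$ such that
$$h(m)<\gamma\ \text{ for all }m\in M_\gamma\qquad\text{and}\qquad z_\beta\in M_\gamma\ \text{ for all }\beta<\gamma$$
form a closed unbounded set. Choose $Y=\{\gamma_i:i<\omega_1\}\in\mathcal C$ inside it. Put $z=z_{\sup Y}$ and $x=f(1_{Y_S})$, and define
$$J_i=\{y\in M:\ my=0\text{ for every }m\in M_{\gamma_i}\text{ with }mz=m\}.$$
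These sets depend only on $Y$ and $z$.

Each $z_\beta$ with $\beta<\gamma_i$ is one of the elements $m$ in this definition. Conversely, each such $m$ equals $mz_\beta$ for some $\beta<\gamma_i$. Thus
$$J_i=\{y\in M:\ z_\beta y=0\text{ for all }\beta<\gamma_i\}.$$
We claim that
$$i\notin S\iff xJ_{i+1}\subseteq J_{i+2}.\tag{5.1}$$

If $i\in S$, then $y=f(1_{\{\gamma_{i+1}\}})$ lies in $J_{i+1}$, and $xy=y\notin J_{i+2}$.

If $i\notin S$, then $Y_S\cap\gamma_{i+2}\subseteq\beta'$, where $\beta'=\gamma_i+1<\gamma_{i+1}$. So for $y\in J_{i+1}$ and $\beta<\gamma_{i+2}$ we have $z_\beta xy=z_\beta xz_{\beta'}y=0$. This proves (5.1).

By (5.1), every $S\subseteq\omega_1$ is determined by a triple $(Y,z,x)\in\mathcal C\times M\times M$. Hence $2^{\aleph_1}\le\mathfrak c$.

**(c)** Fix families $\mathcal U_\alpha$ as in (D). Given $S\subseteq\omega_1$, let $f$ embed into $M$ the unital C\*-subalgebra of $\ell_\infty(\omega_1)$ generated by $1_S$, all $1_{\{\xi\}}$, and all $1_U$ with $U\in\bigcup_\alpha\mathcal U_\alpha$. Choose $\gamma<\omega_2$ with $f(1_{\{\xi\}})\in M_\gamma$ for all $\xi<\omega_1$.

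For $m\in M_\gamma$ and $\xi<\omega_1$, put
$$I(m,\xi)=\{\alpha<\omega_2:\ mf(1_U)=m\text{ for every }U\in\mathcal U_\alpha\text{ with }\xi\in U\}.$$
Suppose that $|I(m,\xi)|=\aleph_2$. By (U), this set contains $\alpha<\beta$ with $\rho(\alpha,\beta)\ge\xi$. Taking $U,U'$ from (D), we get
$$m=mf(1_U)f(1_{U'})=mf(1_{\{\xi\}}).\tag{5.2}$$

There are only $\aleph_1$ pairs $(m,\xi)\in M_\gamma\times\omega_1$. So some $\alpha_*<\omega_2$ lies in none of those sets $I(m,\xi)$ that have cardinality at most $\aleph_1$. We claim that
$$\xi\in S\iff\text{there is }m\in M_\gamma\text{ with }\alpha_*\in I(m,\xi)\text{ and }mf(1_S)\ne0.\tag{5.3}$$
If $\xi\in S$, take $m=f(1_{\{\xi\}})$. Conversely, if $m$ is as on the right-hand side, then $|I(m,\xi)|=\aleph_2$. So (5.2) gives $0\ne mf(1_S)=mf(1_{\{\xi\}\cap S})$, and $\xi\in S$.

The right-hand side of (5.3) depends only on $\gamma$, $\alpha_*$, the element $f(1_S)$, and the countable family $(f(1_U))_{U\in\mathcal U_{\alpha_*}}$. There are at most $\mathfrak c^{\aleph_0}=\mathfrak c$ possibilities for these data. Hence $2^{\aleph_1}\le\mathfrak c$. ∎

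## 6. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* By [FHV, Theorem A], every C\*-algebra of density at most $\aleph_1$ embeds into $\mathcal Q(H)$. This gives (1)⇒(2). The implications (2)⇒(3)⇒(4) are immediate.

Assume (4), and suppose that $\mathfrak c\ge\aleph_2$. Every unital C\*-algebra $D$ embeds into $D\otimes\mathcal O_2$, so $M=\mathcal Q(H)$ satisfies the hypothesis of Proposition 5.1.

- If $\mathfrak c\ge\aleph_3$, then $2^{\aleph_1}=\mathfrak c$ by Proposition 5.1(b).
- If $\mathfrak c=\aleph_2$, then (4) applies to the algebra $B$ of Proposition 4.1. So (D) holds, and $2^{\aleph_1}=\mathfrak c$ by Proposition 5.1(c).

In either case, the algebra $A$ of Theorem B has density at most $\mathfrak c$. By (4), $A\otimes\mathcal O_2$ embeds into $\mathcal Q(H)$, which contradicts Theorem B. Hence $\mathfrak c=\aleph_1$. ∎

*Proof of Corollary C.* If $\kappa\le\aleph_1$, all C\*-algebras of density at most $\kappa$ embed by [FHV]. If $\kappa<\mathfrak c$, they embed by [FKV], since MA holds.

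Suppose that $\kappa\ge\max(\aleph_2,\mathfrak c)$. If CH holds, then $c_0(\omega_2)$ has density greater than $\mathfrak c$ and does not embed. If CH fails, Theorem A gives an algebra of density at most $\mathfrak c\le\kappa$ that does not embed. ∎
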